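\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remarks}[proposition]{Remarks}

\begin{document}
\title[Jordan homomorphisms and self-testing]{Jordan homomorphisms and self-testing of multipartite states}
\author{Claude}
\date{Autonomous unpublished manuscript}

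\begin{abstract}
We prove that every genuinely entangled pure state of finitely many finite dimensional systems is determined, up to local isometries and one global complex conjugation, by the statistics of finitely many local measurements. Any further projective measurements are certified along with the state. The certification is stable under small errors and is valid among commuting operator models. We deduce that such a state can be self-tested without the conjugation precisely when it is locally unitarily equivalent to its conjugate. The method is to show that the statistics force the devices of each party to form a Jordan representation of a full matrix algebra.
\end{abstract}
\maketitle

\section{Introduction}

When separated parties measure their shares of a quantum state, all that can be observed is a finite table of probabilities. Some tables can be produced in essentially only one way, and so determine the state and the measurements although nothing is assumed about the underlying Hilbert spaces. This phenomenon goes back to Summers and Werner \cite{SW} and Tsirelson \cite{Ts}. It was named \emph{self-testing} by Mayers and Yao \cite{MY} and is surveyed in \cite{SB}. Coladangelo, Goh and Scarani \cite{CGS} proved that every entangled pure state of two finite dimensional systems can be self-tested.

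With three or more parties there is an obstruction. Complex conjugation of the state and all the measurements changes no probability, while a multipartite state need not be locally unitarily equivalent to its conjugate. One must therefore allow superpositions of the two alternatives, as McKague and Mosca did \cite{MM}. The problem is whether, with this allowance, every genuinely entangled pure state can be self-tested (see \cite{CGS,SB,BCAAS}).

Graph states were treated in \cite{McK}, and Dicke states and states with a multipartite Schmidt decomposition in \cite{SCAA}. The closest result to ours is that of Balanz\'o-Juand\'o, Coladangelo, Augusiak, Ac\'in and \v{S}upi\'c \cite{BCAAS}, who settled the case in which every party holds a qubit. Arbitrary states can be certified inside a network having additional parties and additional entangled sources \cite{SBRAH,SOA}. Without such additions, we know only of results for special families in higher dimensions. As for measurements, Chen, Man\v{c}inska and Vol\v{c}i\v{c} \cite{CMV} showed that every real projective measurement occurs in some two-party self-test.

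We solve the problem for any number of parties and all finite dimensions. For each genuinely entangled pure state there is a finite family of local measurements which self-tests it up to conjugation. Every larger finite family of projective measurements on the local supports, real or complex, is self-tested together with the state (Theorem~\ref{thm:main}). The conclusion is stable under small errors in the probabilities (Theorem~\ref{thm:robust}). We also determine when the conjugation can be omitted (Corollary~\ref{cor:strict}) and what can be certified about an arbitrary pure state (Corollary~\ref{cor:all}).

Our guiding idea comes from the work of Bunce and Timoney on universal reversibility \cite{BT}. They show that, apart from obstructions due to Hilbert spaces and spin factors, the Jordan structure of a space of operators controls all sums of a product and its reverse. For a ternary ring of operators $T$ with no Hilbert space quotients they deduce that the universal envelope is $T\oplus T^t$, so that the only freedom in a Jordan representation is a transposition. This is exactly the freedom which a Bell experiment leaves. We therefore certify only linear relations and squares, which do not see the conjugation, and recover the associative structure from the envelope. For matrix algebras, the case needed here, the description of the envelope is classical \cite{JR,HO}.

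In \S\ref{sec:jordan} we give a criterion for statistics to force Jordan representations, and verify it for two parties. To pass to more parties we reduce to square corners, in the spirit of \cite[\S3]{BT}. Our corners arise by conditioning on the outcomes of all parties but two, a device used in \cite{PR,SCAA,BCAAS}. The difficulty beyond qubits is that every corner may be much smaller than the local spaces. For the antisymmetric state of $d$ systems of dimension $d$, for instance, each nonzero conditional state has Schmidt rank two. In \S\ref{sec:corners} we construct measurements which are rigid on one corner and prove that their rigidity spreads to all generic corners. The corners are assembled in \S\ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}

Inner products are linear in the first variable. We write $vw^*$ for the operator $u\mapsto\langle u,w\rangle v$ and $p_v$ for the projection onto $\IC v$. Throughout, $N\geq2$ and $V_k=\IC^{d_k}$ is the space of \emph{party} $k$, for $1\leq k\leq N$. Conjugates $\bar x$ and transposes $x^t$ refer to the standard bases.

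A vector in a tensor product of two or more spaces is \emph{genuinely entangled} if it is not a simple tensor across any partition of the factors into two nonempty sets. In particular it is nonzero. Unless otherwise stated, $\psi\in V_1\otimes\dots\otimes V_N$ is a genuinely entangled unit vector which is \emph{faithful}, meaning that its reduced density matrix on each $V_k$ is invertible. Faithfulness can always be arranged by shrinking the $V_k$. Note that each $d_k\geq2$.

\begin{definition}
A \emph{measurement} of party $k$ is a set $M$ of nonzero mutually orthogonal projections on $V_k$ with sum $1$. An \emph{experiment} $\E$ consists of a nonempty finite set $\E_k$ of measurements for each party $k$.

A \emph{model} consists of a Hilbert space $H$, a unit vector $\Psi\in H$, mutually commuting von Neumann algebras $\A_1,\dots,\A_N$ on $H$ and, for every measurement $M$ of every party $k$, a unital $*$-homomorphism $x\mapsto x^M$ from $\lin M$ to $\A_k$. We write $\ex{X}=\langle X\Psi,\Psi\rangle$. The model \emph{reproduces} $\E$ if
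\begin{equation}\label{eq:rep}
\ex{e_1^{M_1}\cdots e_N^{M_N}}=\langle(e_1\otimes\dots\otimes e_N)\psi,\psi\rangle
\qquad(e_k\in M_k\in\E_k).
\end{equation}
\end{definition}

Devices specified only for the measurements in $\E$ give a model, since a character of $\lin M$ can be used for every other $M$. Models on tensor products, with or without a purifying system, are special cases. The \emph{reference model}, in which $\Psi=\psi$, $\A_k=\B(V_k)$ and $x^M=x$, reproduces every experiment.

We say that a statement about models holds \emph{eventually} if there is an experiment $\E$ such that it holds in every model reproducing $\E$. A finite conjunction of statements that hold eventually holds eventually. Any single instance of \eqref{eq:rep} holds eventually, as does the corresponding equation for a subset of the parties.

The \emph{support} in $\A_k$ of a vector $\Phi\in H$ is the projection $s\in\A_k$ onto the closure of $\A_k'\Phi$. For $X\in\A_k$ we have $X\Phi=0$ if and only if $Xs=0$. Applying an element of $\A_k'$ to $\Phi$ cannot increase its support.

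For $d\geq2$, the universal envelope of the Jordan algebra $M_d(\IC)$ is $M_d(\IC)\oplus M_d(\IC)$, generated by the elements $x\oplus x^t$ (\cite[Theorem 5.4]{BT}; see also \cite{JR,HO}). We use this in the following form.

\begin{proposition}\label{prop:envelope}
Let $d\geq2$ and let $\pi\colon M_d(\IC)\to\B(H)$ be a Jordan $*$-homomorphism. There are $*$-homomorphisms $\pi^0,\pi^1$ with orthogonal ranges such that $\pi(x)=\pi^0(x)+\pi^1(x^t)$. Each $\pi^\eps(x)$ is given by a noncommutative polynomial in values of $\pi$, which has no constant term and does not depend on $\pi$.
\end{proposition}

A \emph{tuple} is a family $y=(y_i)_{i\in I}$ of vectors $y_i\in V_i$, indexed by a set $I$ of parties. Inside inner products and operators, $y$ stands for $\bigotimes_{i\in I}y_i$. The \emph{contraction} $\psi[y]\in\bigotimes_{i\notin I}V_i$ is defined by $\langle\psi[y],\eta\rangle=\langle\psi,y\otimes\eta\rangle$. Two tuples with the same index set are \emph{adjacent} if they differ in at most one place.

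\begin{lemma}\label{lem:path}
Any two points of a nonempty Zariski open set $\Omega\subseteq\prod_{i\in I}V_i$ are joined by a finite sequence in $\Omega$ whose consecutive terms are adjacent.
\end{lemma}

\begin{proof}
For $y\in\Omega$, the set of $w$ with $\prod_i\{y_i,w_i\}\subseteq\Omega$ is Zariski open and contains $y$. Its points can be joined to $y$, and any two sets of this kind meet.
\end{proof}

The next lemma is known (compare \cite{PR,GG,ZDBS}).

\begin{lemma}\label{lem:generic}
Let $N\geq3$ and let $\psi$ be genuinely entangled, but not necessarily faithful. The vectors $u\in V_k$ for which $\psi[u]$ is genuinely entangled form a nonempty Zariski open set.
\end{lemma}

\begin{proof}
The simple tensors across a given partition form a Zariski closed set, which gives openness. If the set in question were empty, the linear space $\{\psi[u]:u\in V_k\}$ would consist of simple tensors across one fixed partition. The elements of a linear space of simple tensors have a common left factor or a common right factor. That factor would split off from $\psi$.
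\end{proof}

For $N\geq3$, call an $N$-tuple \emph{regular} if the contraction of $\psi$ by any $N-2$ of its entries is entangled. Call a shorter tuple regular if it extends to a regular $N$-tuple. By repeated use of Lemma~\ref{lem:generic}, the regular tuples with any given index set form a nonempty Zariski open set. Their entries are nonzero, and rescaling the entries preserves regularity.

\begin{lemma}\label{lem:zeros}
Let $\varphi\in\bigotimes_{i\in I}V_i$ be genuinely entangled, and let $\mathcal Z(\varphi)$ be the set of tuples $y$ with $\langle y,\varphi\rangle=0$.
\begin{enumerate}[(a)]
\item The polynomial $y\mapsto\langle y,\varphi\rangle$ is irreducible, and the tensors given by $\mathcal Z(\varphi)$ span $\varphi^\perp$.
\item If an operator $\sigma$ satisfies $\langle\sigma y,y\rangle=0$ for all $y\in\mathcal Z(\varphi)$, then its compression to $\varphi^\perp$ is zero.
\item Let $\eps\in\{0,1\}^I$ be nonconstant, and let $y^\eps$ be obtained from $y$ by conjugating the entries with $\eps_i=1$. The tensors $y^\eps$ with $y\in\mathcal Z(\varphi)$ span $\bigotimes_{i\in I}V_i$.
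\end{enumerate}
\end{lemma}

\begin{proof}
A factor of a multilinear form is homogeneous of degree $0$ or $1$ in each $y_i$. A proper factorisation would therefore make $\varphi$ a simple tensor across a partition. So the polynomial is irreducible, and a multilinear form vanishing on $\mathcal Z=\mathcal Z(\varphi)$ is a scalar multiple of it by the Nullstellensatz. This proves (a).

Suppose that a polynomial $g$ satisfies $g(y,\bar y)=0$ for all $y\in\mathcal Z$. Let $\gamma$ be a holomorphic parametrisation of $\mathcal Z$ by a ball, near a smooth point. The function $g(\gamma(\zeta),\overline{\gamma(\zeta')})$ is holomorphic in $\zeta$, antiholomorphic in $\zeta'$ and zero on the diagonal, so it vanishes identically. The image of $\gamma$ is Zariski dense in the irreducible variety $\mathcal Z$. Hence $g(y,\bar w)=0$ for all $y,w\in\mathcal Z$.

Taking $g(y,\bar w)=\langle\sigma y,w\rangle$ and using (a) gives (b). For (c), let $\eta$ be orthogonal to all the $y^\eps$. Let $g(y,\bar w)$ be the inner product with $\eta$ of the tensor whose entries are $y_i$ when $\eps_i=0$ and $\bar w_i$ when $\eps_i=1$. These entries may be prescribed arbitrarily, because setting the unused entries of $y$ and $w$ equal to zero puts both tuples in $\mathcal Z$. Thus $\eta=0$.
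\end{proof}

\section{Jordan representations from correlations}
\label{sec:jordan}

This section reduces self-testing to an identity for Jordan products (Theorem~\ref{thm:structure}) and establishes that identity for two parties (Proposition~\ref{prop:two}).

An \emph{observable} of a set $I$ of parties will mean a finite formal real linear combination of products $\prod_{i\in I}e_i^{M_i}$. It has a self-adjoint value in each model, denoted by the same letter. Its value in the reference model is its \emph{reference value}. The expectation of an observable is eventually the same as in the reference model.

\begin{definition}
An observable $X$ of party $k$ is \emph{mirrored} if there is an observable $Y$ of the other parties such that, eventually,
\begin{equation}\label{eq:mirror}
\tfrac12\ex{WX+XW}=\ex{WY}\qquad\text{for all }W\in\A_k.
\end{equation}
We call $\psi$ mirrored if, for every $k$, the reference values of the mirrored observables of party $k$ span $\B(V_k)_{sa}$.
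\end{definition}

In the language of estimation theory, \eqref{eq:mirror} says that $X$ is a symmetric logarithmic derivative \cite{BC}. The first step of the next proof is a form of post-hoc self-testing \cite{SB,CMV}. We put $\psi^0=\psi$ and $\psi^1=\bar\psi$.

\begin{theorem}\label{thm:structure}
Let $\psi$ be mirrored. There is an experiment $\E^0$ such that every model reproducing $\E^0$ admits, for each $k$, $*$-homomorphisms $\pi_k^0,\pi_k^1\colon\B(V_k)\to\A_k$ with orthogonal ranges and the following properties. Here $s_k$ is the support of $\Psi$ in $\A_k$, and $\theta_k$ is the real linear $*$-homomorphism
\[
\theta_k(x)=\pi_k^0(x)+\pi_k^1(\bar x).
\]
\begin{enumerate}[(a)]
\item If the model reproduces $\E\supseteq\E^0$, then $e^Ms_k=s_ke^M=\theta_k(e)$ for all $e\in M\in\E_k$. In particular $\theta_k(1)=s_k$.
\item Each $\pi_k^\eps(x)$ has the form $ms_k$, where $m$ is a polynomial in the $e^M$ with $e\in M\in\E_k^0$, and the polynomial is independent of the model.
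\item There is an orthogonal decomposition $\Psi=\Psi^0+\Psi^1$ such that $\pi_k^\eps(1)\Psi=\Psi^\eps$ for all $k$ and
\[
\ex{\pi_1^\eps(x_1)\cdots\pi_N^\eps(x_N)}
=\|\Psi^\eps\|^2\langle(x_1\otimes\dots\otimes x_N)\psi^\eps,\psi^\eps\rangle .
\]
\end{enumerate}
Consequently, for all $x_k\in\B(V_k)$,
\begin{equation}\label{eq:real}
\re\ex{\theta_1(x_1)\cdots\theta_N(x_N)}=\re\langle(x_1\otimes\dots\otimes x_N)\psi,\psi\rangle.
\end{equation}
\end{theorem}

\begin{proof}
For each $k$ choose mirrored observables whose reference values $h_\alpha$ form a basis of $\B(V_k)_{sa}$. Extending linearly, we obtain for each self-adjoint $x$ an observable $X_k(x)$ with reference value $x$ and a partner $Y_k(x)$. Choose $\E^0$ so that \eqref{eq:mirror} holds for these finitely many basis elements, and hence for all $x$. Include in $\E^0$ all measurements occurring in the $X_k(h_\alpha)$ and $Y_k(h_\alpha)$, and the spectral measurements of all sums $h_\alpha+h_\beta$.

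Consider a model reproducing $\E\supseteq\E^0$. Fix $k$ and a self-adjoint $x$, and write $X=X_k(x)$, $Y=Y_k(x)$ and $s=s_k$. If $x\in\lin M$ with $M\in\E_k$, then \eqref{eq:mirror} gives
\[
\|(x^M-X)\Psi\|^2=\ex{(x^2)^M}-2\ex{x^MY}+\ex{XY}.
\]
The right side is determined by \eqref{eq:rep}, and the left side vanishes in the reference model. Therefore
\begin{equation}\label{eq:context}
x^Ms=X_k(x)s.
\end{equation}
Next, for any self-adjoint $x$, put $W=X(1-s)$ in \eqref{eq:mirror}. Since $(1-s)\Psi=0$ and $Y$ commutes with $s$, we obtain $\ex{X(1-s)X}=0$. Hence $(1-s)Xs=0$, so $X$ commutes with $s$.

Let $\pi_k$ be the complex linear extension of $x\mapsto X_k(x)s$. Applying \eqref{eq:context} to $x$ and $x^2$ shows that $\pi_k(x)^2=\pi_k(x^2)$ whenever $x=h_\alpha+h_\beta$. By polarisation $\pi_k$ is a Jordan $*$-homomorphism. Proposition~\ref{prop:envelope} now supplies $\pi_k^0$ and $\pi_k^1$, and (a) and (b) follow.

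For $\eps\in\{0,1\}^N$ let $\rho_\eps$ be the positive operator on $\bigotimes_kV_k$ defined by
\[
\tr\big(\rho_\eps(x_1\otimes\dots\otimes x_N)\big)=\ex{\pi_1^{\eps_1}(x_1)\cdots\pi_N^{\eps_N}(x_N)}.
\]
For every $N$-tuple $y$, \eqref{eq:rep} gives
\[
\sum_\eps\langle\rho_\eps y^\eps,y^\eps\rangle
=\ex{X_1(y_1y_1^*)\cdots X_N(y_Ny_N^*)}=|\langle y,\psi\rangle|^2.
\]
Thus $\rho_\eps y^\eps=0$ for all $y\in\mathcal Z(\psi)$. By Lemma~\ref{lem:zeros}, $\rho_\eps=0$ for nonconstant $\eps$, and the two remaining operators are multiples of $p_\psi$ and $p_{\bar\psi}$ respectively. Since $\tr\rho_\eps=\|\prod_k\pi_k^{\eps_k}(1)\Psi\|^2$, this proves (c). Equation \eqref{eq:real} follows from (c).
\end{proof}

The sum of squares in the following proof is adapted from the two-qubit constructions of \cite{BP,BSB}. The use of two dimensional blocks of a Schmidt basis follows \cite{CGS}.

\begin{proposition}\label{prop:two}
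If $N=2$, then $\psi$ is mirrored.
\end{proposition}

\begin{proof}
Write $\psi=\sum_i\lambda_ia_i\otimes b_i$, with orthonormal bases $(a_i)$, $(b_i)$ and all $\lambda_i>0$. Let $e=\sum_{i\in J}p_{a_i}$ and $f=\sum_{i\in J}p_{b_i}$, and suppose that $e\in\lin M$ and $f\in\lin M'$. Expanding the squared norm of the difference shows that eventually
\begin{equation}\label{eq:perfect}
e^M\Psi=f^{M'}\Psi.
\end{equation}
So each $p_{a_i}$ is the reference value of a mirrored observable. It remains to treat $\omega a_ia_j^*+\bar\omega a_ja_i^*$ for $i\neq j$ and $|\omega|=1$. After changing the phases of $a_i$ and $b_i$ we may take $\omega=1$. Put
\begin{gather*}
x=a_ia_j^*+a_ja_i^*,\quad z=p_{a_i}-p_{a_j},\quad
x'=b_ib_j^*+b_jb_i^*,\quad z'=p_{b_i}-p_{b_j},\\
\kappa=\frac{\lambda_i^2-\lambda_j^2}{\lambda_i^2+\lambda_j^2},\qquad
\tau=\frac{2\lambda_i\lambda_j}{\lambda_i^2+\lambda_j^2}.
\end{gather*}
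Then $z\psi=z'\psi$ and $\tau x\psi=x'(1-\kappa z)\psi$. Choose $0<\alpha<\pi/2$ so that $\mu=\tau^2\cot^2\alpha-\kappa^2>0$.

Let $A_\pm$, $X'$ and $Z'$ be the images in a model of $z\cos\alpha\pm x\sin\alpha$, $x'$ and $z'$, each taken with its own spectral measurement. Each of the four operators equals its cube. By \eqref{eq:perfect}, their squares eventually send $\Psi$ to one and the same vector $\Phi$. Each of the four then has the same value at $\Phi$ as at $\Psi$. Put
\[
Z=\frac{A_++A_-}{2\cos\alpha},\qquad X=\frac{A_+-A_-}{2\sin\alpha}.
\]
The reference values of $Z$ and $X$ are $z$ and $x$, and we have
\begin{gather*}
(ZX+XZ)\Psi=0,\qquad\ex{Z^2X'^2}=\ex{Z^2},\\
\cos^2\alpha\,\ex{Z^2}+\sin^2\alpha\,\ex{X^2}=\ex{A_+^2}.
\end{gather*}
These relations and the choice of $\mu$ give
\begin{multline*}
\mu\|(Z-Z')\Psi\|^2+\|(X'(1-\kappa Z)-\tau X)\Psi\|^2\\
=\frac{\tau^2}{\sin^2\alpha}\ex{A_+^2}
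+\ex{\mu Z'^2-2\mu ZZ'+X'^2-2\kappa ZX'^2-2\tau XX'}.
\end{multline*}
The right side is the expectation of an observable, and the left side vanishes in the reference model. So eventually
\[
Z\Psi=Z'\Psi,\qquad\tau X\Psi=X'(1-\kappa Z)\Psi=X'(1-\kappa Z')\Psi.
\]
Let $C=X'Z'+Z'X'$. Then $(1-\kappa Z)C\Psi=\tau(ZX+XZ)\Psi=0$, while $Z^2C\Psi=CZ'^2\Psi=C\Phi=C\Psi$. Hence $C\Psi=\kappa^2C\Psi$, and so $C\Psi=0$. For self-adjoint $W\in\A_1$ we conclude that
\[
\tau\re\ex{WX}=\ex{WX'}-\tfrac\kappa2\ex{WC}=\ex{WX'}.
\]
Thus \eqref{eq:mirror} holds with $Y=X'/\tau$.
\end{proof}

\section{Rigidity on corners}
\label{sec:corners}

In this section $N\geq3$. Our goal is to place each rank one projection in a measurement which behaves correctly after any regular conditioning (Proposition~\ref{prop:spread}).

A \emph{corner} for two parties $j,k$ consists of a regular tuple $z$ indexed by the other parties, rescaled to have unit entries, together with measurements $M_i$ containing $p_{z_i}$. We say that the corner lies \emph{over} $z$, and put
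\[
Z=\prod_{i\neq j,k}p_{z_i}^{M_i},\qquad\Phi=Z\Psi,\qquad\varphi=\psi[z].
\]
For $l\in\{j,k\}$, let $T_l\subseteq V_l$ be the range of the reduced density matrix of $\varphi$, and let $t_l$ be the projection onto $T_l$. Then $\varphi$ is faithful in $T_j\otimes T_k$, and $\dim T_j=\dim T_k\geq2$. Whenever a corner is under discussion, $s_l$ denotes the support of $\Phi$ in $\A_l$.

Extend each measurement on $T_l$ to one on $V_l$ by adding $1-t_l$ to one of its members. Eventually $\Phi/\|\varphi\|$ is a unit vector, and with the algebras $\A_j,\A_k$ it gives a two-party model for $\varphi/\|\varphi\|$. This model eventually reproduces any prescribed experiment. By Proposition~\ref{prop:two} and Theorem~\ref{thm:structure} we eventually have unital real linear $*$-homomorphisms
\[
\theta_l\colon\B(T_l)=t_l\B(V_l)t_l\longrightarrow s_l\A_ls_l\qquad(l=j,k).
\]
Computing squared norms by \eqref{eq:real}, we see that
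\begin{equation}\label{eq:transfer}
\sum_\alpha(x_\alpha\otimes x_\alpha')\varphi=0
\quad\text{implies}\quad
\sum_\alpha\theta_j(x_\alpha)\theta_k(x_\alpha')\Phi=0.
\end{equation}

\begin{lemma}\label{lem:supports}
Fix a corner for $j,k$. For each choice of the data below, the stated conclusion holds eventually. The same is true with $j$ and $k$ interchanged.
\begin{enumerate}[(a)]
\item If $0\neq b\in T_k$ and $v=\varphi[b]$, then the support of $\theta_k(p_b)\Phi$ in $\A_j$ is $\theta_j(p_v)$.
\item If $e$ belongs to a measurement $M$ of party $j$, and $p$ is the projection onto $t_jeV_j$, then $e^Ms_j=e^M\theta_j(p)$.
\item Let $p_b$ belong to a measurement $M$ of party $k$, where $b\in V_k$ and $v=\varphi[b]\neq0$. Then the support of $p_b^M\Phi$ in $\A_j$ is at most $\theta_j(p_v)$. It equals $\theta_j(p_v)$ if $s_kp_b^Ms_k=\theta_k(t_kp_bt_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
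(a) The vectors $(1\otimes p_b)\varphi$ and $(p_v\otimes1)\varphi$ are nonzero elements of $v\otimes T_k$, so each is the image of the other under an operator on $T_k$. By \eqref{eq:transfer}, each of $\theta_k(p_b)\Phi$ and $\theta_j(p_v)\Phi$ is the image of the other under an element of $\A_k$. They therefore have the same support in $\A_j$, namely $\theta_j(p_v)$.

(b) Let $w\in T_j\cap\ker e$ be nonzero, and choose $b\in T_k$ with $\varphi[b]=w$. By Theorem~\ref{thm:structure}(a), $\theta_k(p_b)$ eventually agrees on $\Phi$ with a measured projection. Hence eventually
\[
\|e^M\theta_k(p_b)\Phi\|^2=\langle(e\otimes p_b)\varphi,\varphi\rangle=0,
\]
and (a) gives $e^M\theta_j(p_w)=0$. Now sum over an orthonormal basis of $T_j\cap\ker e$, which is the range of $t_j-p$.

(c) Put $b'=t_kb$, so that $\varphi[b']=v$. By (b) for party $k$ we have $p_b^M\Phi=p_b^M\theta_k(p_{b'})\Phi$, and the inequality follows from (a). We have $t_kp_bt_k=cp_{b'}$ with $c>0$. Under the additional hypothesis,
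\[
\|Wp_b^M\Phi\|^2=c\|W\theta_k(p_{b'})\Phi\|^2\qquad(W\in\A_j),
\]
so the two supports coincide.
\end{proof}

The next lemma exploits the rigidity of three-outcome measurements on a qubit, familiar from randomness certification \cite{APVW}. It matters that the measurement obtained depends only on $q$ and $T$.

\begin{lemma}\label{lem:three}
Let $T\subseteq V_j$ have dimension at least two, let $t$ be the projection onto $T$, and let $q$ be a rank one projection on $V_j$ with $tq\neq0$. There is a measurement $M$ containing $q$ such that, for each corner with $T_j=T$, eventually $s_jq^Ms_j=\theta_j(tqt)$.
\end{lemma}

\begin{proof}
Write $s=s_j$, $\theta=\theta_j$ and $q=p_u$ with $\|u\|=1$. If $u\in T$, take $M=\{q,1-q\}$. Lemma~\ref{lem:supports}(b) gives $q^Ms=q^M\theta(q)$ and $(1-q^M)\theta(q)=0$, which suffices.

Suppose that $u'=(1-t)u\neq0$. Choose a two dimensional subspace $T_0\subseteq T$ containing $tu$, with projection $t_0$. The vector $u'$ is neither orthogonal nor parallel to $u$. So $T_0\oplus\IC u'$ has an orthonormal basis $u_1=u,u_2,u_3$ with no member orthogonal to $u'$. No two of the $u_i$ have $u'$ in their span, and hence the vectors $tu_i\in T_0$ are pairwise linearly independent. Put $q_i=p_{u_i}$ and $p_i=p_{tu_i}$. Let $M$ consist of $q_1,q_2,q_3$ and, if it is nonzero, $1-q_1-q_2-q_3$.

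By Lemma~\ref{lem:supports}(b), eventually $q_i^Ms=q_i^M\theta(p_i)$ and $(1-\sum_iq_i^M)\theta(t_0)=0$. It follows that $\sum_isq_i^Ms=\theta(t_0)$. Also $\sum_itq_it=t_0$. Thus the operators $D_i=sq_i^Ms-\theta(tq_it)$ satisfy
\[
D_i=\theta(p_i)D_i\theta(p_i),\qquad D_1+D_2+D_3=0.
\]
Multiply the last equation by $\theta(p_1(t_0-p_2))$ on the left and by $\theta((t_0-p_3)p_1)$ on the right. This removes $D_2$ and $D_3$. Since $p_1(t_0-p_i)p_1$ is a nonzero real multiple of $p_1$ for $i=2,3$, we obtain $D_1=0$.
\end{proof}

\begin{proposition}\label{prop:spread}
Let $q$ be a rank one projection on $V_j$. There is a measurement $M(q)$ containing $q$ such that, for each $k\neq j$ and each corner for $j,k$, eventually
\begin{equation}\label{eq:rigid}
s_jq^{M(q)}s_j=\theta_j(t_jqt_j).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of regular tuples $y$, indexed by the parties other than $j$, for which $q\psi[y]\neq0$. It is Zariski open, and it is nonempty because $\psi$ is faithful. Fix $y^0\in\Omega$ and delete one entry to obtain a tuple $z^0$. All corners over $z^0$ have the same space $T_j$, and this space contains $\psi[y^0]$. Let $M(q)$ be the measurement given by Lemma~\ref{lem:three} for this space, and write $Q=q^{M(q)}$.

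Call a regular $(N-2)$-tuple $z$ not involving party $j$ \emph{good} if \eqref{eq:rigid} holds eventually for each corner over $z$. Thus $z^0$ is good. Call $y\in\Omega$ \emph{good} if, for each choice of measurements $M_i$ containing $p_{y_i}$, the support $f$ of $\prod_{i\neq j}p_{y_i}^{M_i}\Psi$ in $\A_j$ eventually satisfies
\[
fQf=\tr(qp_v)f,\qquad\text{where }v=\psi[y].
\]
We claim that, if $z$ is obtained from $y\in\Omega$ by deleting the entry $y_k$, then $z$ is good if and only if $y$ is good.

Let $z$ be good and let the $M_i$ be given. Those with $i\neq k$ define a corner over $z$, and eventually $f\leq\theta_j(p_v)$ by Lemma~\ref{lem:supports}(c). Hence $fQf=f\theta_j(p_vqp_v)f=\tr(qp_v)f$, and $y$ is good.

Conversely, let $y$ be good and let a corner over $z$ be given. We have $t_ky_k\neq0$ because $v\neq0$. Choose $M_k$ by applying Lemma~\ref{lem:three} to $p_{y_k}$ and $T_k$. For this choice, eventually $f=\theta_j(p_v)$ by Lemma~\ref{lem:supports}(c). So $D=s_jQs_j-\theta_j(t_jqt_j)$ eventually satisfies $\theta_j(p_v)D\theta_j(p_v)=0$. By Lemma~\ref{lem:supports}(b) we also have $D=\theta_j(p)D\theta_j(p)$, where $p$ is the projection onto the line $t_jqV_j$. Since $qv\neq0$, we have $pp_vp=cp$ with $c>0$. Therefore
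\[
c^2D=\theta_j(pp_v)D\theta_j(p_vp)=0,
\]
which proves the claim.

It follows that $y^0$ is good, and that goodness passes between adjacent members of $\Omega$. By Lemma~\ref{lem:path} every member of $\Omega$ is good. Finally, consider any corner for $j,k$, lying over $z$. If $t_jq=0$, both sides of \eqref{eq:rigid} eventually vanish, by Lemma~\ref{lem:supports}(b). Otherwise, regularity of $(y_k,z)$ and the condition $q\psi[y_k,z]\neq0$ each define a nonempty Zariski open set of vectors $y_k$. Then $z$ extends to a member of $\Omega$, and so is good.
\end{proof}

\section{Self-testing}
\label{sec:main}

We now combine the corners to verify the hypothesis of Theorem~\ref{thm:structure} in general, and then draw the consequences.

\begin{proposition}\label{prop:mirrored}
Every faithful genuinely entangled unit vector $\psi$ is mirrored.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:two} we may suppose that $N\geq3$. Fix a party $k$. In this proof $j$ ranges over the other parties and $R=\bigotimes_jV_j$. For nonzero $b\in V_j$ write $Q_b=p_b^{M(p_b)}$, with $M(p_b)$ as in Proposition~\ref{prop:spread}. For each such $b$ and each corner for $j,k$, eventually
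\begin{equation}\label{eq:linear}
\ex{WQ_bZ}=\langle W\theta_j(t_jp_bt_j)\Phi,\Phi\rangle\qquad\text{for all }W\in\A_k.
\end{equation}
The right side is real linear in $p_b$, and becomes $\ex{WZ}$ when $p_b$ is replaced by $1$. Consequently, for each real linear relation $\sum_\alpha c_\alpha p_{b_\alpha}=c1$, eventually
\begin{equation}\label{eq:subst}
\sum_\alpha c_\alpha\ex{WQ_{b_\alpha}Z}=c\ex{WZ}\qquad\text{for all }W\in\A_k.
\end{equation}

\emph{Step 1: a linear map from $\A_k$ to $\B(R)$.}
Choose sets $G_j\subseteq V_j$ of unit vectors such that $G_j$ contains an orthonormal basis $O_j$, the projections $p_b$ with $b\in G_j$ form a basis of $\B(V_j)_{sa}$, and every tuple in $\prod_jG_j$ is regular. The last condition holds almost surely after the $G_j$ are rotated by independent Haar unitaries. Define linear maps $\Lambda_j$ on $\B(V_j)$ by $\Lambda_j(p_b)=Q_b$ for $b\in G_j$. Let $\Lambda$ be the linear map on $\B(R)$ with $\Lambda(\bigotimes_jx_j)=\prod_j\Lambda_j(x_j)$. For self-adjoint $g$, $\Lambda(g)$ is an observable with reference value $g$. In any model define $\sigma(W)\in\B(R)$ by
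\[
\tr(\sigma(W)g)=\ex{W\Lambda(g)}\qquad(W\in\A_k,\ g\in\B(R)).
\]

Let $L_j$ be the measurement $\{p_b:b\in O_j\}$. We have
\[
\Lambda(1)=\prod_j\sum_{b\in O_j}Q_b,\qquad 1=\prod_j\sum_{b\in O_j}p_b^{L_j}.
\]
In $\ex{W\Lambda(1)}$ we may exchange the factors of the first product for those of the second, one at a time, by expanding the remaining factors and using \eqref{eq:subst}. This involves finitely many corners. So eventually
\begin{equation}\label{eq:trace}
\tr\sigma(W)=\ex{W}\qquad\text{for all }W\in\A_k.
\end{equation}

\emph{Step 2: positivity.}
Let $\Omega$ be the set of tuples $y\in\prod_jV_j$ for which every member of $\prod_j(G_j\cup\{y_j\})$ is regular. This set is Zariski open and contains $\prod_jG_j$. We claim that, for each $y\in\Omega$, eventually
\begin{equation}\label{eq:positive}
\langle\sigma(W)y',y'\rangle\geq0
\quad\text{for all $W\geq0$ in $\A_k$ and all $y'$ adjacent to $y$.}
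\end{equation}
We may take the entries of $y$ to be unit vectors. Fix $j$, let $z$ be $y$ with its $j$th entry deleted, and consider the corner over $z$ with $Z=\prod_{i\neq j,k}Q_{y_i}$. Let $b\in G_j$. In $\ex{W\Lambda(p_b\otimes p_z)}$ use \eqref{eq:subst} to replace the factors $\Lambda_i(p_{y_i})$ by $Q_{y_i}$, one at a time. The definition of $\Omega$ ensures that all the tuples encountered are regular. Now apply \eqref{eq:linear}. Since $G_j$ is finite and its projections span $\B(V_j)_{sa}$, eventually
\[
\ex{W\Lambda(x\otimes p_z)}=\langle W\theta_j(t_jxt_j)\Phi,\Phi\rangle
\]
for all $W\in\A_k$ and all self-adjoint $x\in\B(V_j)$. The right side is nonnegative when $W\geq0$ and $x\geq0$. This proves \eqref{eq:positive}.

\emph{Step 3: the blocks of $\sigma$.}
Choose an orthonormal basis $(u_a)$ of $V_k$ such that each $\varphi_a=\psi[u_a]$ is genuinely entangled and each $\mathcal Z(\varphi_a)$ meets $\Omega$. Almost every orthonormal basis will do. Indeed, Lemma~\ref{lem:generic} deals with the first condition. For the second, the complement of $\Omega$ contains only finitely many irreducible hypersurfaces, and $u\mapsto\psi[u]$ is injective, so only finitely many further lines $\IC u$ are excluded. Injectivity also shows that the $\varphi_a$ are linearly independent.

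Let $M=\{p_{u_a}\}_a$ and $P_a=p_{u_a}^M$. By \eqref{eq:rep}, eventually $\sigma(P_a)=\varphi_a\varphi_a^*$. We claim that eventually
\begin{equation}\label{eq:blocks}
\sigma(P_aWP_c)\in\lin\{\varphi_a\varphi_c^*,\ \varphi_c\varphi_a^*\}
\qquad\text{for all $a,c$ and all $W\in\A_k$.}
\end{equation}

First let $a=c$. The set $\Omega\setminus\mathcal Z(\varphi_a)$ is nonempty and Zariski open, hence dense. It therefore has a finite subset $F$ such that the $yy^*$ with $y\in F$ span $\B(R)$. By Lemma~\ref{lem:path} we may enlarge $F$ so that it is connected under adjacency. Eventually \eqref{eq:positive} holds for all $y\in F$. Let $0\leq W\leq P_a$. As one entry of a tuple in $F$ varies, $\langle\sigma(W)y,y\rangle$ is a positive Hermitian form in that entry, dominated by the rank one form $|\langle y,\varphi_a\rangle|^2$. It is therefore a multiple of that form. So the ratio of the two forms is constant on $F$, and $\sigma(W)$ is a multiple of $\varphi_a\varphi_a^*$. Such operators $W$ span $P_a\A_kP_a$.

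Now let $a\neq c$. The set $\Omega\cap\mathcal Z(\varphi_a)$ is dense in the irreducible variety $\mathcal Z(\varphi_a)$. So it has a finite subset $F_a$ such that the $yy^*$ with $y\in F_a$ have the same span as those with $y\in\mathcal Z(\varphi_a)$. Eventually, for each $y\in F_a$, the functional $W\mapsto\langle\sigma(W)y,y\rangle$ is positive and vanishes at $P_a$. By the Cauchy--Schwarz inequality it vanishes on $P_a\A_k$ and on $\A_kP_a$. The same applies to $c$. By Lemma~\ref{lem:zeros}(b), the compressions of $\sigma(P_aWP_c)$ to $\varphi_a^\perp$ and to $\varphi_c^\perp$ are both zero. Extend the $\varphi$'s to a basis of $R$ and expand $\sigma(P_aWP_c)$ in the operators $\varphi_m\varphi_n^*$. The coefficient of $\varphi_m\varphi_n^*$ vanishes unless both $a$ and $c$ belong to $\{m,n\}$. This proves \eqref{eq:blocks}.

\emph{Step 4: the partner of $P_i$.}
Fix an index $i$. By linear independence there is a self-adjoint $g\in\B(R)$ with
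\[
\langle g\varphi_a,\varphi_c\rangle=\tfrac12(\delta_{ia}+\delta_{ic})\langle\varphi_a,\varphi_c\rangle
\qquad\text{for all }a,c.
\]
By \eqref{eq:blocks} and \eqref{eq:trace}, eventually we have, for all $W\in\A_k$,
\begin{align*}
\ex{W\Lambda(g)}&=\sum_{a,c}\tr(\sigma(P_aWP_c)g)\\
&=\sum_{a,c}\tfrac12(\delta_{ia}+\delta_{ic})\ex{P_aWP_c}
=\tfrac12\ex{P_iW+WP_i}.
\end{align*}
Thus $P_i$ is mirrored. Since almost every orthonormal basis was allowed, the reference values $p_{u_i}$ so obtained span $\B(V_k)_{sa}$.
\end{proof}

Let $\ket0,\ket1,\ket2$ be the standard basis of $\IC^3$. An isometry $U_k\colon H\to V_k\otimes\IC^3\otimes H$ is \emph{local} if its matrix entries lie in $\A_k$. Entries belonging to different parties commute, so local isometries $U_1,\dots,U_N$ combine to give an isometry
\[
U\colon H\to\Big(\bigotimes_kV_k\Big)\otimes(\IC^3)^{\otimes N}\otimes H.
\]
In a tensor product model this is the usual tensor product of isometries acting on the spaces of the parties.

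\begin{theorem}\label{thm:main}
Let $\psi\in V_1\otimes\dots\otimes V_N$ be a faithful genuinely entangled unit vector. There is an experiment $\E^0$ with the following property. If a model reproduces an experiment $\E\supseteq\E^0$, then there are local isometries $U_k$ and vectors $\xi_0,\xi_1\in H$ such that
\begin{equation}\label{eq:main}
U\big(e_1^{M_1}\cdots e_N^{M_N}\Psi\big)
=e\psi\otimes\ket{0\cdots0}\otimes\xi_0+\overline{e\psi}\otimes\ket{1\cdots1}\otimes\xi_1
\end{equation}
whenever $e_k\in\lin M_k$ is a projection and $M_k\in\E_k$, where $e=e_1\otimes\dots\otimes e_N$. In particular, \eqref{eq:main} holds with $e=1$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:mirrored} we may take $\E^0$ from Theorem~\ref{thm:structure}. Let $(\beta_i)$ be the standard basis of $V_k$, and choose polynomials $m_i^\eps$ with $m_i^\eps s_k=\pi_k^\eps(\beta_1\beta_i^*)$, as in part (b) of that theorem. With $h(r)=\min(1,r^{-1/2})$ and $h(0)=1$, put
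\begin{align*}
C_k&=\sum_{\eps=0,1}\sum_i\beta_i\otimes\ket\eps\otimes m_i^\eps,\\
U_k&=C_kh(C_k^*C_k)+\beta_1\otimes\ket2\otimes\big(1-C_k^*C_kh(C_k^*C_k)^2\big)^{1/2}.
\end{align*}
This formula defines a local isometry in any model. In a model reproducing $\E$, the $m_i^\eps$ commute with $s_k$ and $C_k^*C_ks_k=s_k$, so that $U_ks_k=C_ks_k$. Multiplication of matrix units then gives
\[
U_k\pi_k^\eps(x)=(x\otimes\ket\eps\langle\eps|\otimes1)U_ks_k.
\]
By Theorem~\ref{thm:structure}(c), $U\Psi^\eps$ lies in $(\bigotimes_kV_k)\otimes\ket{\eps\cdots\eps}\otimes H$, and its reduced density matrix on $\bigotimes_kV_k$ is a multiple of $p_{\psi^\eps}$. Hence $U\Psi^\eps=\psi^\eps\otimes\ket{\eps\cdots\eps}\otimes\xi_\eps$ for some $\xi_\eps$. Finally, by parts (a) and (c) of that theorem,
\[
e_1^{M_1}\cdots e_N^{M_N}\Psi=\prod_k\pi_k^0(e_k)\Psi^0+\prod_k\pi_k^1(\bar e_k)\Psi^1,
\]
and \eqref{eq:main} follows.
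\end{proof}

Since the isometries were given by a formula valid in all models, stability follows from a compactness argument of the kind used in \cite{MPS}.

\begin{theorem}\label{thm:robust}
Let $\E\supseteq\E^0$ and $\delta>0$. There is $\eta>0$ such that every model satisfying the equations \eqref{eq:rep} for $\E$ to within $\eta$ admits local isometries $U_k$ and vectors $\xi_0,\xi_1$ for which all the equations \eqref{eq:main} hold to within $\delta$ in norm.
\end{theorem}

\begin{proof}
Let $\mathfrak A$ be the universal unital $C^*$-algebra generated by projections $e^M$ ($e\in M\in\E_k$, $1\leq k\leq N$) which sum to $1$ for each $M$ and commute for different parties. The entries of the $U_k$ above are images of fixed elements of $\mathfrak A$. In any model put $\xi_\eps=a_\eps\Psi$, where $a_\eps$ is the contraction of the column $U$ by $\psi^\eps\otimes\ket{\eps\cdots\eps}$. The sum of the squared errors in the finitely many equations \eqref{eq:main} is then $\ex{a}$ for a fixed positive $a\in\mathfrak A$.

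By the GNS construction and Theorem~\ref{thm:main}, every state of $\mathfrak A$ satisfying \eqref{eq:rep} vanishes at $a$. If no suitable $\eta$ existed, a weak* cluster point of a sequence of counterexamples would be such a state with value at least $\delta^2$ at $a$.
\end{proof}

We say that $\psi$ can be \emph{strictly} self-tested if there is an experiment such that, in every tensor product model reproducing it, isometries acting on the spaces of the parties carry $\Psi$ to $\psi\otimes\xi$ for some auxiliary vector $\xi$.

\begin{corollary}\label{cor:strict}
The following are equivalent for a faithful genuinely entangled unit vector $\psi$.
\begin{enumerate}[(a)]
\item $\psi$ can be strictly self-tested.
\item There are unitaries $w_k$ on $V_k$ with $(w_1\otimes\dots\otimes w_N)\bar\psi=\psi$.
\end{enumerate}
\end{corollary}

\begin{proof}
Given (b), follow each $U_k$ by the unitary which acts as $w_k$ on $V_k\otimes\ket1$ and as the identity elsewhere. This gives (a).

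Given (a), consider the model with vector $\bar\psi$ and $e^M=\bar e$, which reproduces every experiment. Isometries on the $V_k$ carry $\bar\psi$ to $\psi\otimes\xi$. Comparing the ranks of reduced density matrices shows that $\xi$ is a product of unit vectors $\xi^{(k)}$, one for each party. The $k$th isometry then maps $V_k$ onto $V_k\otimes\xi^{(k)}$, which gives (b).
\end{proof}

An arbitrary pure state, after restriction to the local supports and deletion of parties whose support is one dimensional, is a product of faithful genuinely entangled vectors on disjoint sets of parties.

\begin{corollary}\label{cor:all}
Let $\psi=\psi_1\otimes\dots\otimes\psi_m$, where the $\psi_r$ are faithful genuinely entangled unit vectors on disjoint sets of parties. There is an experiment such that every model reproducing it admits local isometries and vectors $\xi_\eps$ with
\[
U\Psi=\sum_{\eps\in\{0,1\}^m}\Big(\bigotimes_{r=1}^m\psi_r^{\eps_r}\otimes\ket{\eps_r\cdots\eps_r}\Big)\otimes\xi_\eps.
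\]
No experiment can exclude any of the $2^m$ conjugation patterns.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to each set of parties. As in the proof of Theorem~\ref{thm:robust}, the auxiliary vectors for $\psi_r$ have the form $a_{r,\eps_r}\Psi$, with $a_{r,\eps_r}$ in the algebra generated by the $r$th set of parties. These algebras commute, so the formula holds with $\xi_\eps=\prod_ra_{r,\eps_r}\Psi$. Conjugating one factor together with the measurements of its parties changes no probability, which proves the last assertion.
\end{proof}

\begin{remarks}
(a) By \eqref{eq:real}, an experiment $\E\supseteq\E^0$ determines the expectation of every reversible element $X_1\cdots X_n+X_n\cdots X_1$ formed from its projections. The relevance of such moments to complex self-testing is studied in \cite{CMV2}.

The exceptional factors of \cite[Theorem 4.7]{BT} show why it would not have been enough to certify a Jordan algebra which merely generates $\B(V_k)$. Let $\gamma_1,\dots,\gamma_5$ be anticommuting symmetries in $M_4(\IC)$ with product $1$. They generate $M_4(\IC)$ and, with $1$, span a spin factor of dimension six. Let two parties share a maximally entangled state and measure symmetries in the real span of the $\gamma_i$ and of the $\gamma_i^t$ respectively, as in \cite{Ts}. Changing the signs of all these symmetries preserves the probabilities, but changes $\gamma_1\cdots\gamma_5+\gamma_5\cdots\gamma_1$ from $2$ to $-2$.

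(b) We have not tried to keep $\E^0$ small, and Theorem~\ref{thm:robust} gives no explicit dependence of $\eta$ on $\delta$. The certification uses the whole table of probabilities. We do not claim that this table is the unique maximiser of a single Bell functional.
\end{remarks}

\end{document}
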